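\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Conj}[Def]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ol}{\overline}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title{Integral generation theorem for special cycles on orthogonal modular varieties}
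\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be the modular variety of an even lattice of signature $(n,2)$ whose
discriminant group $D$ has $t$ generators. We prove that, for $n\ge c=c(r,t)$,
the special cycles of codimension $r$ generate $H^{2r}(X,\Z[1/\Delta])$ modulo
torsion, where $\Delta\le (2|D|)^c$ does not depend on $n$. This gives the
integral Hodge conjecture in degree $2r$, modulo torsion, at all primes not
dividing $\Delta$. Moreover, we identify the homology of $X$ in this degree,
modulo torsion and away from $\Delta$, with a module of Siegel modular forms.
We also solve the integral basis problem for cusp forms of every degree, under
analogous conditions on the weight and the prime.
\end{abstract}

\section{Introduction}
Let $X$ be an orthogonal modular variety of dimension $n$. With rational
coefficients, the following facts on its special cycles are known.
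\begin{itemize}\setlength{\itemsep}{-3pt}
\item The special cycles of codimension $r$ are the Fourier coefficients of a
Siegel modular form of degree $r$ and weight $1+n/2$ (Kudla--Millson \cite{KM}).
\item They span $H^{2r}(X,\Q)$ if $4r<n$ (Bergeron--Li--Millson--M{\oe}glin
\cite{BLMM}). This contains the Noether--Lefschetz conjecture for K3 surfaces.
\item Under hypotheses on the lattice, the resulting lift of cusp forms is
injective (Bruinier--Funke \cite{BF}, Kiefer--Zuffetti \cite{KZ}).
\end{itemize}
The second statement is a strong form of the Hodge conjecture, and it leaves
open whether special cycles generate the \emph{integral} cohomology. For
divisors on the moduli stack of K3 surfaces, the integral Picard group has been
computed by Di Lorenzo--Fringuelli--Vistoli \cite{DFV}. We know of no general
result on integral generation in codimension $r\ge2$. The theorem of
\cite{BLMM} shows that special cycles generate a subgroup of finite index, but
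it gives no bound for the primes dividing this index.

For definite lattices, the corresponding question is the integral basis
problem: are modular forms with integral coefficients integral combinations of
theta series? Over $\C$, the basis problem was solved by B\"ocherer \cite{Bo}
for Siegel modular forms of level one and large weight, and by M\"uller
\cite{Mu} for the Weil representation in degree one. Integral results for
quaternary forms and degree one are due to Emerton \cite{Em} and Hida
\cite{Hi}. Both questions are instances of the problem of nonvanishing mod $p$
of theta lifts, for which we refer to Prasanna \cite{Pr}.

In this paper, we answer both questions in every degree, for lattices of large
rank, outside a set of primes whose product is polynomially bounded in the
discriminant. Outside this set, we obtain the following statements.
\begin{itemize}\setlength{\itemsep}{-3pt}
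\item Every $p$-integral Siegel modular form satisfying an obvious necessary
condition is the generating series of a $p$-integral homology class
(Theorem \ref{Thm:main} (1)).
\item Special cycles generate $H^{2r}(X,\Z_{(p)})$ modulo torsion
(Theorem \ref{Thm:main} (2)).
\item Every $p$-integral cusp form for the Weil representation is a
$p$-integral combination of the theta series of one genus
(Theorem \ref{Thm:basis}).
\end{itemize}
The lower bound for the rank depends on the degree and on the number of
generators of the discriminant group, but not on its order.

Over $\C$, such statements are usually derived from an inner product formula
and the nonvanishing of an $L$-value. This does not work mod $p$, because the
algebraic part of the $L$-value may be divisible by $p$, even for very large
$p$. We use the inner product formula only to show that theta series span a
subspace of \emph{small codimension} mod $p$. Our main tool is then a
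multiplication theorem: products of two such subspaces contain every form which
vanishes to a fixed order at the boundary. The remaining cusp forms are reached
by the action of ${\rm Sp}_{2g}(\Z[1/2])$. We do not treat torsion classes or
the excluded primes, so we do not obtain the full integral Hodge conjecture.

In Section \ref{Sec:2}, we collect notation and the results which we quote.
Section \ref{Sec:3} contains the statements. In Section \ref{Sec:4}, we bound
the codimension of the space of theta series mod $p$, and in Section
\ref{Sec:5} we prove the multiplication theorem. Section \ref{Sec:6} completes
the solution of the basis problem. In Section \ref{Sec:7}, we pass to special
cycles. Two appendices, Sections \ref{Sec:8} and \ref{Sec:9}, supply a lemma on
the Koszul complex and an integral formula for averages of Schwartz functions.

\section{Preliminaries}\label{Sec:2}
\subsection{Siegel modular forms}
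Let $g\ge1$, $d:=g(g+1)/2$ and $G:={\rm Sp}_{2g}$. We denote by
$\Gamma(N)\subset G(\Z)$ the principal congruence subgroup. The letter $N$
always stands for a multiple of $4$, and $\delta_N:=[\Gamma(4):\Gamma(N)]$. We
put $e(x):=e^{2\pi ix}$ and
\[\vartheta_\mu(\tau):=\sum_{x\in\mu+\Z^g}e(x\,\tau\,{}^tx)\qquad
(\mu\in(\tfrac12\Z/\Z)^g).\]
These forms of weight $1/2$ and level $4$ have no common zero on the Satake
compactification \cite{Ig}. For $k\in\frac12\Z$, let $S_k(N)$ be the space of
cusp forms of degree $g$ for $\Gamma(N)$ with the automorphy factor of
$\vartheta_0^{2k}$. We say that $T$ \emph{occurs} in
$f=\sum a_f(T)e(\tr T\tau)$ if $a_f(T)\ne0$.

Let $p\nmid N$ be a prime. We fix a valuation ring $\oo$ of $\ol\Q\subset\C$
over $p$, with maximal ideal $\mm$ and residue field $\F=\ol\F_p$. The forms in
$S_k(N)$ with coefficients in $\oo$ make up a free $\oo$-module $S_k(N)_\oo$ of
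finite rank, and the same holds without cuspidality. A bar denotes reduction of
Fourier expansions mod $\mm$. In particular, $\ol S_k(N)$ is the reduction of
$S_k(N)_\oo$.

For $k\in\Z$, the action of $G(\Z)$ preserves integrality, by the $q$-expansion
principle \cite[Chap.~V]{FC}. Every element of $G(\Z[1/2])$ is the product of
an element of $G(\Z)$ and a block upper triangular matrix. Hence $G(\Z[1/2])$
also preserves integrality, and it acts on $\bigcup_j\ol S_k(2^jN)$.

\subsection{Vanishing orders at the boundary}
We fix a ${\rm GL}_g(\Z)$-admissible smooth projective cone decomposition of
the cone of positive semidefinite matrices with rational radical, fine enough
to give a boundary with strict normal crossings. Let $\mathcal B$ be the set of
primitive integral generators of its rays. It is finite modulo
${\rm GL}_g(\Z)$. Let $\psi:\mathcal B\to\Z_{>0}$ be the values of an invariant
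polarization function.

Let $Y_N$ be the corresponding connected toroidal compactification of level $N$
over $\F$, with reduced boundary $\partial_N$ and Hodge line bundle $\omega$.
We use the following facts from \cite[IV.5--6, V.1--2, V.5]{FC}.
\begin{itemize}\setlength{\itemsep}{-3pt}
\item $Y_N$ is smooth and projective of dimension $d$, with canonical bundle
$\omega^{g+1}(-\partial_N)$. The pair $(Y_N,\partial_N)$ has a smooth
projective model over $\Z[1/N,e(1/N)]$.
\item The map $\pi:Y_N\to Y_4$ is finite, flat and Galois with group
$\Gamma(4)/\Gamma(N)$. Locally, it adjoins $(N/4)$-th roots of the equations of
the components of $\partial_4$.
\item Let $E$ be the boundary divisor having multiplicity $N\psi(b)$ along the
components attached to $b\in\mathcal B$. It is compatible with $\pi^*$. The
bundle $\omega$ is semiample, and there is an integer $\kappa>0$ such that
$\omega^\kappa(-E)$ is relatively ample on the model of $Y_4$.
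\end{itemize}
From now on, $p$ is larger than a constant depending on $g$. Then $p>d$, and
the $\vartheta_\mu$ have no common zero on $Y_4$, so that they generate a square
root $\omega^{1/2}$ of $\omega$. For $k\in\frac12\Z$ and $\beta\ge0$, we put
\[\cL(k,\beta):=\omega^k(-\lfloor\beta E\rfloor-\partial_N),\qquad
\ol S_k^{\,\beta}(N):=H^0(Y_N,\cL(k,\beta)).\]

\begin{Lem}\label{Lem:van}
If $k>g+1+\kappa\beta$, then $H^i(Y_N,\cL(k,\beta))=0$ for $i>0$. If moreover
$\beta$ is a positive integer, the same holds for $\omega^k(-\beta E)$.
\end{Lem}
\begin{proof}
Take a rational number $\beta'$ slightly larger than $\beta$ in the first case,
and slightly smaller in the second. The $\Q$-divisor
$H=(k-g-1)\omega-\beta'E$ is ample, and the bundle in question is
$K_{Y_N}+\lceil H\rceil$. Since $(Y_N,\partial_N)$ lifts to $W_2(\F)$ and
$p>d$, we have $H^j(Y_N,-\lceil H\rceil)=0$ for $j<d$ by
\cite[Theorem 5.1]{MO}. Serre duality gives the claim.
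\end{proof}

In particular, $\ol S_k^{\,0}(N)=\ol S_k(N)$ for $k>g+1$. For such $k\in\Z$,
the toroidal charts show that $f\in\ol S_k(N)$ lies in $\ol S_k^{\,\beta}(N)$
if and only if
\begin{equation}\label{Eq:order}
\tr(Tb)>\beta\psi(b)\quad\text{for all }b\in\mathcal B,\ \sigma\in G(\Z)
\text{ and all }T\text{ occurring in }f|\sigma .
\end{equation}

\begin{Lem}\label{Lem:mult}
Let $F_1,\dots,F_s$ be modular forms of weight $w$ and $2$-power level $N_0$,
with algebraic coefficients and without common zero on the Satake
compactification. Suppose that $p$ is larger than a constant depending on the
$F_i$. If $N_0\mid N$ and $k>(d+1)w+g+1+\kappa\beta$, then
\[\ol S_k^{\,\beta}(N)=\sum_i\ol F_i\,\ol S_{k-w}^{\,\beta}(N),\qquad
S_k(N)_\oo=\sum_iF_i\,S_{k-w}(N)_\oo.\]
\end{Lem}
\begin{proof}
For large $p$, the $F_i$ are integral and have no common zero on $Y_{N_0}$,
hence none on $Y_N$. The first equality follows from Lemma \ref{Lem:van} and
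Lemma \ref{Lem:Koszul} with $Z=0$. The second follows from the case $\beta=0$
by Nakayama's lemma.
\end{proof}

\subsection{Theta series}\label{Subsec:theta}
Let $K$ be an even lattice with quadratic form $Q(x)=\frac12(x,x)$ and
discriminant form $D=K^\vee/K$, and put $V:=K\otimes\Q$. For $x\in V^g$, we
write $Q(x):=\frac12((x_i,x_j))$. The Weil representation $\varpi$ of $G(\A_f)$
on $\cS(V(\A_f)^g)$ commutes with the linear action of ${\rm O}(V)(\A_f)$. In
odd rank, $G$ is to be replaced by its metaplectic cover. We put
\[\iota_K:=\sum_{\mu\in D^g}1_{\mu+\widehat K^g}\otimes e_\mu
\in\cS(V(\A_f)^g)\otimes\C[D^g].\]
Let $\rho_D$ be the representation of $G(\widehat\Z)$ on $\C[D^g]$ for which
$\iota_K$ is invariant under $\varpi\otimes\rho_D$. It depends only on $D$. A
modular form of \emph{type} $\rho_D$ satisfies $f|\gamma=\rho_D(\gamma)f$ for
$\gamma\in G(\Z)$. Its components have level $N$ if $2|D|$ divides $N$. We
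write $a_f(T,\mu)$ for its Fourier coefficients.

If $V$ is positive definite of dimension $2k$, the theta series
\[\theta(\varphi):=\sum_{x\in V^g}\varphi(x)e(\tr Q(x)\tau)\]
has weight $k$, and
\begin{equation}\label{Eq:theta}
\theta(\varphi)|\gamma=\theta(\varpi(\gamma)^{-1}\varphi)\qquad(\gamma\in G(\Q)).
\end{equation}
The forms $\theta(h\iota_K)$ with $h\in{\rm O}(V)(\A_f)$ are the \emph{theta
series of the genus of $K$}. They are the vector valued theta series of the
lattices in this genus, with their discriminant forms identified with $D$.

Now let $q\ne p$ be a prime, and let $V$ have any signature. Suppose that
$V_q=U\oplus V_0\oplus U'$, where $U$ and $U'$ are dual isotropic spaces of
dimension $2g$, orthogonal to $V_0$. The Fourier transform in the variable
$(U')^g$ turns $\varphi\in\cS(V_q^g)$ into a function
\[\widehat\varphi:U^g\times U^g=M_{2g}(\Q_q)\longrightarrow\cS(V_0^g).\]
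In this mixed model \cite{Ku}, with $\varpi_0$ the Weil representation for
$V_0$, we have
\begin{equation}\label{Eq:mixed}
(\varpi(x)\widehat\varphi)(b)=\varpi_0(x)\widehat\varphi(bx)\qquad(x\in G(\Q_q)).
\end{equation}
All these operations preserve $\oo$-valued functions.

\begin{Def}
We denote by $\cS^\circ(V_q)$ the $\oo$-module generated, for all such
decompositions of $V_q$, by the $\oo$-valued $\varphi$ for which
$\widehat\varphi$ is supported on ${\rm GL}_{2g}(\Q_q)$.
\end{Def}
This module is stable under $G(\Q_q)\times{\rm O}(V_q)$. If
$\varphi\in\cS^\circ(V_q)$ and $\varphi'\in\cS((V'_q)^g)$ is $\oo$-valued, then
$\varphi\otimes\varphi'\in\cS^\circ(V_q\oplus V_q')$.

\subsection{Special cycles}
Let $L$ be an even lattice of signature $(n,2)$ with discriminant form $D$, and
$V:=L\otimes\Q$. Let $\DD$ be one component of the space of oriented negative
planes in $V_\R$. Let $\Gamma_L$ be the group of isometries of $L$ which
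preserve $\DD$ and act trivially on $D$. We regard
$X_L:=[\Gamma_L\backslash\DD]$ as a smooth Deligne--Mumford stack, so that its
homology and cohomology are those of the group $\Gamma_L$. Let $\lambda$ be the
first Chern class of the Hodge line bundle.

We fix $r\ge1$, and let $0\le g\le r$. Suppose that $x\in V^g$ spans a positive
definite space of dimension $j$. The planes orthogonal to $x$ form a subdomain
$\DD_x$ of codimension $j$. For a congruence subgroup $\Gamma$ preserving
$\DD$, the finite map $[\Gamma_x\backslash\DD_x]\to[\Gamma\backslash\DD]$
defines an algebraic class $Z(x)\in H^{2j}(\Gamma,\Z)$. If $\Gamma$ fixes
$\varphi\in\cS(V(\A_f)^g)$, we put
\[Z(T,\varphi):=\sum_x\varphi(x)\,Z(x)\,(-\lambda)^{r-\rank T},\]
where $x$ runs over the $\Gamma$-orbits of such tuples with $Q(x)=T$. This is a
class of degree $2r$. For $\Gamma=\Gamma_L$ and
$\varphi=1_{\mu+\widehat L^g}$, we write $Z(T,\mu)\in H^{2r}(X_L,\Z)$.

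\begin{Thm}[Kudla--Millson \cite{KM}]\label{Thm:KM}
For $z\in H_{2r}(\Gamma,\C)$, the series
\[F_z(\varphi):=\sum_T\langle Z(T,\varphi),z\rangle\,e(\tr T\tau)\]
is a holomorphic modular form of degree $g$ and weight $1+n/2$, and
$F_z(\varphi)|\gamma=F_z(\varpi(\gamma)^{-1}\varphi)$ for $\gamma\in G(\Q)$.
\end{Thm}
We also need the pullback formula \cite{KM}, \cite[\S3]{YZZ}. Suppose that
$V=V_1\oplus V_2$ with $V_2$ positive definite, and that $z$ is the image of a
homology class $z_1$ of a congruence subgroup of ${\rm O}(V_1)$ fixing
$\varphi_1$. Then
\begin{equation}\label{Eq:pull}
F_z(\varphi_1\otimes\varphi_2)=F_{z_1}(\varphi_1)\,\theta(\varphi_2).
\end{equation}

\begin{Thm}[Bergeron--Li--Millson--M{\oe}glin \cite{BLMM}]\label{Thm:BLMM}
If $4r<n$, then all of $H^{2r}(\Gamma,\Q)$ is of Hodge type $(r,r)$, and it is
spanned by the classes $Z(x)\lambda^{r-j}$.
\end{Thm}
In both theorems, the case of a general $\Gamma$ follows from that of a neat
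subgroup by transfer.

\section{Conjecture and Results}\label{Sec:3}
The statement which we expect is the following.
\begin{Conj}\label{Conj}
Let $L$ be an even lattice of signature $(n,2)$ whose discriminant form $D$ is
generated by $t$ elements. If $n$ and $p$ are larger than a constant depending
only on $r$ and $t$, and $p\nmid|D|$, then special cycles generate
$H^{2r}(X_L,\Z_{(p)})$ modulo torsion.
\end{Conj}

We prove it apart from a polynomially bounded set of primes. For a ring
$R\subset\C$, let $M_k^{(g)}(\rho_D)^*_R$ be the module of modular forms $f$ of
degree $g$, weight $k$ and type $\rho_D$, with coefficients in $R$, such that
\begin{equation}\label{Eq:star}
a_f(T,\mu)\ne0,\quad u\in\Z^g,\quad Tu=0\quad\Longrightarrow\quad\mu u=0 .
\end{equation}
This condition is empty if $D=0$. It holds for $F_z^{(g)}:=F_z(\iota_L)$,
because $Q(x)u=0$ implies $xu=0$ when $x$ spans a definite space.

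\begin{Thm}\label{Thm:main}
For $r,t\ge1$, there is a constant $c=c(r,t)$ with the following property. For
every discriminant form $D$ generated by $t$ elements, there is a positive
integer $\Delta\le(2|D|)^c$ such that, for every even lattice $L$ of signature
$(n,2)$ with $n\ge c$ and discriminant form $D$, and every prime
$p\nmid\Delta$, the following statements hold.
\begin{enumerate}\setlength{\itemsep}{-3pt}
\item The map $z\mapsto F_z^{(r)}$ induces an isomorphism
\[H_{2r}(X_L,\Z_{(p)})/{\rm torsion}\ \cong\ M^{(r)}_{1+n/2}(\rho_D)^*_{\Z_{(p)}}.\]
\item The special cycles $Z(T,\mu)$, with $T$ of size $r$, generate
$H^{2r}(X_L,\Z_{(p)})$ modulo torsion.
\end{enumerate}
\end{Thm}

\begin{Rem}
\begin{enumerate}\setlength{\itemsep}{-3pt}
\item In particular, no prime $p>(2|D|)^c$ divides the index of the algebraic
classes in $H^{2r}(X_L,\Z)/{\rm torsion}$.
\item The integer $\Delta$ is independent of $n$. For example, one integer
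$\Delta=\Delta(r)$ serves for all even unimodular lattices with $n\ge c$.
\item We have not computed $c$. We make no claim for the moduli of K3 surfaces,
where $n=19$.
\end{enumerate}
\end{Rem}

The counterpart for definite lattices is as follows.
\begin{Thm}\label{Thm:basis}
For $g,t\ge1$, there is a constant $c=c(g,t)$ with the following property. For
every discriminant form $D$ generated by $t$ elements, there is a positive
integer $\Delta\le(2|D|)^c$ such that the following holds for all
$p\nmid\Delta$. If $K$ is a positive definite even lattice of rank $2k\ge c$
with discriminant form $D$, then every cusp form of degree $g$, weight $k$ and
type $\rho_D$ with coefficients in $\Z_{(p)}$ is a $\Z_{(p)}$-linear
combination of the theta series of the genus of $K$.
\end{Thm}

\section{Codimension of the space of theta series}\label{Sec:4}
Let $\Sigma$ be a finite set of primes with $2\in\Sigma$ and $p\notin\Sigma$.
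We call an even lattice $K$ \emph{admissible} if $K_q$ is unimodular for
$q\notin\Sigma$, and splits off $2g$ hyperbolic planes for $q\in\Sigma$. Note
that $E_8\otimes\Z_q$ is a sum of four hyperbolic planes. We put
\[\cS^\circ(K):=\bigotimes_{q\in\Sigma}\cS^\circ(V_q)\otimes
\bigotimes_{q\notin\Sigma}1_{K_q^g}.\]
If $K$ is positive definite, let $\Theta(K)$ be the $\oo$-module spanned by the
$\theta(h\varphi)$ with $\varphi\in\cS^\circ(K)$ and $h\in{\rm O}(V)(\A_f)$. It
depends only on the genus of $K$, and it does not change when $K$ is replaced
by an admissible sublattice of $2$-power index.

\begin{Lem}\label{Lem:Theta}
\begin{enumerate}\setlength{\itemsep}{-3pt}
\item $\Theta(K)$ consists of cusp forms whose levels have all their prime
factors in $\Sigma$. In even rank, it is stable under $G(\Z[1/2])$.
\item We have $\Theta(K)\Theta(K')\subset\Theta(K\oplus K')$ and
$\vartheta_\mu\Theta(K)\subset\Theta(K\oplus A_1)$, where $A_1$ is $\Z$ with
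$Q(x)=x^2$.
\end{enumerate}
\end{Lem}
\begin{proof}
If $\widehat\varphi$ is supported on invertible matrices and $\varphi(x)\ne0$,
then the $U$-component of $x$ has rank $g$. Hence only positive definite $T$
occur in the elements of $\Theta(K)$. By \eqref{Eq:theta}, the same is true of
their translates under $G(\Z)$, so they are cusp forms. The other assertions
follow from \eqref{Eq:theta} and the properties of $\cS^\circ(V_q)$.
\end{proof}

In the rest of this section, $K$ is admissible and positive definite of rank
$2k$, where $k\ge4g+2$ is an integer. We let $N$ be a multiple of the level of
$K$ whose set of prime factors is $\Sigma$.

For $q\in\Sigma$, we use the mixed model given by a splitting
$K_q=\Z_q^{2g}\oplus K_{0,q}\oplus\Z_q^{2g}$. For $b\in{\rm GL}_{2g}(\Z/N\Z)$,
we define $\varphi_b\in\cS^\circ(K)$ by
\[\widehat\varphi_{b,q}:=1_{b+NM_{2g}(\Z_q)}\otimes1_{K_{0,q}^g}\qquad(q\in\Sigma).\]
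By \eqref{Eq:mixed}, we have $\theta(h\varphi_b)\in S_k(N)$.

\begin{Prop}\label{Prop:C}
The series $\theta(h\varphi_b)$ span $S_k(N)$ over $\C$.
\end{Prop}
\begin{proof}
Let $f\in S_k(N)$ be orthogonal to all of them, and regard $f$ as a function on
$G(\Q)\backslash G(\A)$. Let $\varphi$ be the product of $\varphi_1$ and the
Gaussian. Then the theta lift of $f$ to ${\rm O}(V)$ defined by $\varphi$ is
zero. Since $2k>4g+2$, the Siegel--Weil formula in degree $2g$ holds in the
range of absolute convergence. By Rallis' inner product formula \cite{Ra,Li},
the square of the norm of this lift is a positive multiple of
\[I:=\int_{G(\A)}\langle\varpi(x)\varphi,\varphi\rangle\,
\ol{\langle xf,f\rangle}\,dx .\]

At infinity, both the Gaussian and $f$ are lowest weight vectors of the
holomorphic discrete series of weight $k$. So the integral over $G(\R)$
contributes a positive constant.

Let $q\in\Sigma$. By \eqref{Eq:mixed}, the element $x$ fixes $\varphi_q$ if
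$x\equiv1\bmod N$, and otherwise moves the support of $\widehat\varphi_q$ off
itself. So these places also contribute positive constants.

Outside $\Sigma$, the Cartan decomposition shows that the matrix coefficient of
$\varphi$ has absolute value $\nu(x)^{-k}$. Here
$\nu(x):=[x\Lambda:x\Lambda\cap\Lambda]$, and $\Lambda$ is the standard
symplectic lattice. A lattice of rank $2g$ has at most $\nu^{2g}$ sublattices
of index $\nu$, and as many superlattices. Hence at most $\nu^{4g}$ cosets
modulo the maximal compact subgroup satisfy $\nu(x)=\nu$. For some $C>0$, we
obtain
\[0=|I|\ge C\Big(1-\sum_{\nu\ge2}\nu^{4g-k}\Big)\langle f,f\rangle .\]
The sum is at most $\zeta(2)-1<1$, and therefore $f=0$.
\end{proof}

\begin{Prop}\label{Prop:Had}
There is a set of primes, with product at most $N^{C(g,k)}$, such that for $p$
outside this set and outside $\Sigma$, the subspace
$\ol{\Theta(K)}\cap\ol S_k(N)$ has codimension less than $\delta_N/4$ in
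$\ol S_k(N)$.
\end{Prop}
\begin{proof}
Here $C$ denotes various constants depending on $g$ and $k$. We recall two
consequences of Siegel's estimate (cf.\ \cite{Kl}). First, $f\in S_k(N)$ is
determined by the $a_{f|\sigma}(T)$ with $\tr T\le C$, where $\sigma$ runs over
$\Gamma(N)\backslash G(\Z)$ modulo translations. There are $O(\delta_NN^{-d})$
such $\sigma$ and $O(N^d)$ such $T$, so that
\[m:=\dim S_k(N)\le C\delta_N .\]
Second, by the estimate for the level one form $\prod_\sigma f|\sigma$, with
$\sigma\in\Gamma(N)\backslash G(\Z)$, the form $f$ is determined by the
$a_f(T)$ with $\tr T\le C\delta_N$. Note that $\delta_N\le N^C$.

The function $N^{2g^2}\varphi_b$ is supported in $(N^{-1}\widehat K)^g$, and
its nonzero values are $N$-th roots of unity. The Galois group permutes these
functions, by multiplying the last $g$ columns of $b$ by a unit. Hence the
functions
\[\varphi={\rm Tr}_{\Q(e(1/N))/\Q}(\zeta N^{2g^2}\varphi_b)\qquad(\zeta^N=1)\]
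lie in $\cS^\circ(K)$ and span the same complex space as the $\varphi_b$. Their
values are integers of absolute value at most $N$.

By Proposition \ref{Prop:C}, we can choose a basis $\theta_1,\dots,\theta_m$ of
$S_k(N)$ among the $\theta(h\varphi)$ for these $\varphi$. We can then choose
$T_1,\dots,T_m$ of trace at most $C\delta_N$ such that the integer
\[\mathcal D:=\det(a_{\theta_i}(T_j))\]
is nonzero. By a packing argument, a positive definite even lattice of rank
$2k$ has at most $CB^k$ vectors with $Q(x)\le B$, for $B\ge1$. Hence
$|a_{\theta_i}(T_j)|\le N^C$, and Hadamard's inequality gives
$|\mathcal D|\le N^{C\delta_N}$.

If the codimension at $p$ is at least $\delta_N/4$, then the matrix has corank
at least $\delta_N/4$ mod $p$, so that $p^{\lceil\delta_N/4\rceil}$ divides
$\mathcal D$. The product of the primes with this property is at most $N^{4C}$.
\end{proof}

\section{Products of theta series}\label{Sec:5}
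We fix $e_0\ge1$ such that $\mathcal H:=\omega^{\kappa e_0}(-e_0E)$ is
relatively very ample on the model of $Y_4$. We also fix a multiple $a$ of $4$
with $a\ge(d+1)\kappa e_0+4g+2$, and put
\[\cA:=\omega^a(-(d+1)e_0E),\qquad \beta_0:=(2d+3)(d+1)e_0+d+1 .\]
These data depend only on $g$. By Lemma \ref{Lem:van}, we have
$H^i(Y_4,\pi_*\cO_{Y_N}\otimes\cA\otimes\mathcal H^{-i})=0$ for $i>0$. By
Castelnuovo--Mumford regularity, $\pi_*\cO_{Y_N}\otimes\cA$ is generated by its
sections. This means that
\begin{equation}\label{Eq:fibre}
H^0(Y_N,\cA)\longrightarrow H^0(\pi^{-1}(y),\cA)\quad
\text{is surjective for all }y\in Y_4(\F),
\end{equation}
where $\pi^{-1}(y)$ is the scheme-theoretic fibre, of length $\delta_N$.

\begin{Thm}\label{Thm:prod}
Let $k'\ge(2d+2)a$ be an integer. Let $W\subset\ol S_a(N)$ and
$W'\subset\ol S_{k'}(N)$ be subspaces of codimension less than $\delta_N/4$.
Then every $\Gamma(4)$-stable subspace $W''\subset\ol S_{a+k'}(N)$ containing
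$WW'$ contains $\ol S_{a+k'}^{\,\beta_0}(N)$.
\end{Thm}
\begin{proof}
We put $\cA':=\cA^{2d+2}\otimes\omega^{k'-(2d+2)a}$, $R:=H^0(Y_N,\cA)$ and
$R':=H^0(Y_N,\cA')$. Then $R\subset\ol S_a(N)$ and $R'\subset\ol S_{k'}(N)$.

\emph{Step 1: a large subspace whose square multiplies into $W''$.}
Let $\mathcal C$ be the space of linear forms on $H^0(Y_N,\cA\otimes\cA')$
which vanish on its intersection with $W''$. For $l\in\mathcal C$, consider the
bilinear form $B_l(u,v):=l(uv)$ on $R\times R'$. It vanishes on
$(W\cap R)\times(W'\cap R')$, so that its rank is less than $\delta_N/2$.

Choose $l_0\in\mathcal C$ for which this rank $s$ is maximal. Let $I\subset R$
and $I'\subset R'$ be the left and right kernels of $B_{l_0}$. We claim that
\begin{equation}\label{Eq:Fl}
B_l(I,I')=0\quad\text{for all }l\in\mathcal C .
\end{equation}
The argument is that of Flanders \cite{Fl}. Take an invertible $s\times s$
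block of $B_{l_0}$, and border it by $u\in I$ and $v\in I'$. The corresponding
minor of $B_{l_0}+xB_l$ vanishes for all $x\in\F$. Its linear term in $x$ is
$B_l(u,v)$ times the determinant of the block. This proves \eqref{Eq:Fl}.

Let $u'\in I$ and $w\in H^0(Y_N,\cA'\otimes\cA^{-1})$. For every $u\in R$, we
have $l_0(u\cdot u'w)=l_0(u'\cdot uw)=0$. Thus $u'w\in I'$. Let
$J\subset H^0(Y_N,\cA^2)$ be the span of the products of two elements of $I$
and of their translates under $\Gamma(4)$. By \eqref{Eq:Fl} and the stability
of $W''$, we get
\begin{equation}\label{Eq:cond}
J\cdot H^0(Y_N,\cA'\otimes\cA^{-1})\subset W'' .
\end{equation}

\emph{Step 2: the base ideal $\mathcal J$ of $J$ contains $\cO(-E)$.}
Let $y\in Y_4(\F)$, and trivialize $\cA$ near $y$. The algebra of $\pi^{-1}(y)$
is a product of complete intersections. Hence it has a linear form $\epsilon$
for which $(u,v)\mapsto\epsilon(uv)$ is nondegenerate. By \eqref{Eq:fibre}, the
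image of $I$ in this algebra has dimension greater than $\delta_N/2$, so it is
not isotropic. Therefore $J$ has nonzero image in the algebra.

The Galois group is transitive on the points $y'$ over $y$. It follows that
$\mathcal J_{y'}\not\subset\mm_y\widehat\cO_{y'}$ for each of them. We have
\[\widehat\cO_{y'}=\widehat\cO_y[\xi_1,\dots,\xi_j]/(\xi_i^{N/4}-x_i),\]
where $x_1\cdots x_j$ is an equation of $\partial_4$, and $j=0$ in the
interior. The monomials $\xi^\alpha$ with $0\le\alpha_i<N/4$ form a basis over
$\widehat\cO_y$. The inertia group has order prime to $p$, acts on them by
distinct characters, and preserves $\mathcal J_{y'}$. Hence
$\mathcal J_{y'}\widehat\cO_{y'}$ contains some $\xi^\alpha$, and so it
contains $x_1\cdots x_j$. As $E\ge\pi^*\partial_4$, the claim follows.

\emph{Step 3.} We apply Lemma \ref{Lem:Koszul} with $\cP=\cA^2$,
$\cF=\cA\otimes\cA'$ and $Z=E$. For $1\le i\le d$, the bundle
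$\cF\otimes\cP^{-i-1}$ is a positive power of $\cA$ times a nonnegative power
of $\omega$. By Lemma \ref{Lem:van}, it has no higher cohomology. Together with
\eqref{Eq:cond}, we obtain
\[\ol S^{\,\beta_0}_{a+k'}(N)\subset H^0(Y_N,\cF(-(d+1)E))\subset W''.\qedhere\]
\end{proof}

\section{Description of cusp forms by theta series}\label{Sec:6}
\subsection{Lowering the order of vanishing}
\begin{Prop}\label{Prop:lower}
Suppose that $p$ and $k\in\Z$ are larger than a constant depending on $g$. Let
$W$ be a $G(\Z[1/2])$-stable space of cusp forms mod $\mm$ of weight $k$, and
let $0<\beta\le\beta_0$. If $W$ contains $\ol S_k^{\,\beta}(4N)$, then it
contains $\ol S_k^{\,\beta/4}(N)$.
\end{Prop}
\begin{proof}
Put $\Lambda:=\Z^{2g}$ and
$\gamma_0:={\rm diag}(2\cdot1_g,\frac12\cdot1_g)$. For
$\gamma\in G(\Z)\gamma_0$, we call an isotropic subspace $P\subset\Q^{2g}$
\emph{good for $\gamma$} if
\[\gamma\Lambda\cap P=2(\Lambda\cap P),\]
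and \emph{bad} otherwise. There are only finitely many lattices
$\gamma\Lambda$, and $\Gamma(4)$ preserves each of them. A subspace of a good
space is good. Hence the boundary components attached to the bad spaces form a
closed subset $Z_\gamma$ of the Satake compactification of level $4$. Every $P$
is contained in $\sigma(\Q^g\oplus0)$ for some $\sigma\in G(\Z)$, and it is
then good for $\sigma\gamma_0$. Thus the $Z_\gamma$ have empty intersection.

It follows that there are forms $F_1,\dots,F_s$ of level $4$ and a common
integral weight $w$, with algebraic coefficients and without common zero, such
that each $F_i$ vanishes on some $Z_{\gamma_i}$. For $b\in\mathcal B$, let
$P_b\subset\Q^g=\Q^g\oplus0$ be the column space of $b$. Let
$\sigma\in G(\Z)$. If $\gamma_i\sigma P_b$ is bad for $\gamma_i$, then
$\tr(Tb)>0$ for all $T$ occurring in $F_i|\gamma_i\sigma$. This form has level
$16$, so that $\tr(Tb)\ge1/16$. Replacing the $F_i$ by a fixed power, we may
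assume that in this situation
\begin{equation}\label{Eq:bad}
\tr(Tb)>\beta_0\psi(b)\quad\text{for all }T\text{ occurring in }F_i|\gamma_i\sigma .
\end{equation}
The $F_i$ depend only on $g$.

By Lemma \ref{Lem:mult}, it suffices to show that $\ol F_if\in W$ for
$f\in\ol S_{k-w}^{\,\beta/4}(N)$. The form $(\ol F_if)|\gamma_i$ has level
$4N$. Since $W$ is stable, it suffices to check \eqref{Eq:order} for this form.
Fix $\sigma$ and $b$, and put $P:=\gamma_i\sigma P_b$. If $P$ is bad, the
required inequality follows from \eqref{Eq:bad}.

Suppose that $P$ is good. We write
\[\gamma_i\sigma=\sigma'\begin{pmatrix}u&*\\0&{}^tu^{-1}\end{pmatrix},\qquad
\sigma'\in G(\Z).\]
Goodness means that $u(\Z^g\cap P_b)=2(\Z^g\cap uP_b)$. Therefore $u/2$ agrees
on $P_b$ with some $u_0\in{\rm GL}_g(\Z)$, and
$u\,b\,{}^tu=4u_0b\,{}^tu_0$. Every index occurring in $f|\gamma_i\sigma$ has
the form $T={}^tuT'u$, with $T'$ occurring in $f|\sigma'$. By \eqref{Eq:order}
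for $f$, we get
\[\tr(Tb)=4\tr(T'u_0b\,{}^tu_0)>\beta\psi(b).\]
Multiplication by $\ol F_i|\gamma_i\sigma$ preserves this inequality.
\end{proof}

\subsection{The excluded primes}
Let $D$ be generated by $t$ elements. Let $N_0\ge4$ be a fixed power of $2$, put
$N:=2N_0|D|$, and let $\Sigma$ be the set of prime factors of $N$.

By \cite[Corollary 1.10.2]{Ni}, there is a positive definite even lattice $K_D$
of rank at most $t+8$ with discriminant form $D$. A genus is determined by its
signature and its discriminant form \cite[Corollary 1.9.4]{Ni}, and the latter
determines the signature mod $8$. Hence every positive definite $K$ of large
rank with discriminant form $D$ lies in the genus of some $K_D\oplus E_8^j$. In
particular, it is admissible.

\begin{Prop}\label{Prop:all}
There are $C=C(g,t)$ and a positive integer $\Delta_0\le N^C$, depending only
on $g$, $t$, $N_0$ and $D$, such that
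\[S_k(N)_\oo\subset\Theta(K)\]
for all $p\nmid\Delta_0$ and all positive definite $K$ of rank $2k\ge C$ with
discriminant form $D$.
\end{Prop}
\begin{proof}
Put $K':=K_D\oplus A_1^\varepsilon\oplus E_8^{j_0}$, where
$\varepsilon\in\{0,1\}$ makes the rank $2k'$ even. We take $j_0=j_0(g)$ so large
that all the conditions on weights below hold. Then $k'$ is bounded in terms of
$g$ and $t$. Put $K'':=E_8^{a/4}\oplus K'$ and $k'':=a+k'$.

Let $j$ be the least integer with $4^j>\beta_0N\max\psi$, and put $N_1:=4^jN$.
Then $N_1\le CN^2$. Let $\Delta_0$ be the product of the primes in $\Sigma$,
the primes below the constants depending on $g$ in Section \ref{Sec:2} and
Proposition \ref{Prop:lower}, and the primes excluded by Proposition
\ref{Prop:Had} for $E_8^{a/4}$ and $K'$ at level $N_1$. Then
$\Delta_0\le N^C$.

For $p\nmid\Delta_0$, Theorem \ref{Thm:prod} and Lemma \ref{Lem:Theta} give
$\ol S_{k''}^{\,\beta_0}(N_1)\subset\ol{\Theta(K'')}$. Applying Proposition
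\ref{Prop:lower} $j$ times, we get
$\ol S_{k''}^{\,\beta}(N)\subset\ol{\Theta(K'')}$ for $\beta=4^{-j}\beta_0$. On
$Y_N$, we have $\lfloor\beta E\rfloor=0$. Hence
\[\ol S_{k''}(N)\subset\ol{\Theta(K'')}.\]
So every $f\in S_{k''}(N)_\oo$ is congruent to an element of $\Theta(K'')$, of
some level $N'$ divisible by $N$ and with prime factors in $\Sigma$. The order
of $\Gamma(N)/\Gamma(N')$ is prime to $p$. After averaging, we may thus assume
that $N'=N$. Nakayama's lemma now gives $S_{k''}(N)_\oo\subset\Theta(K'')$.

By Lemma \ref{Lem:mult} for the $\vartheta_\mu$ and Lemma \ref{Lem:Theta} (2),
we obtain inductively
\[S_{k''+s/2}(N)_\oo\subset\Theta(K''\oplus A_1^s)\qquad(s\ge0).\]
Finally, $E_8$ contains $A_1^8$ with index $16$. So, if the rank of $K$ is
large, a lattice in its genus contains some $K''\oplus A_1^s$ with $2$-power
index. Then $\Theta(K)=\Theta(K''\oplus A_1^s)$.
\end{proof}

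\subsection{Proof of Theorem \ref{Thm:basis}}\label{Subsec:basis}
We take $N_0=4$ and $\Delta:=\Delta_0\,|G(\Z/N\Z)|$. Let $f$ be as in the
theorem. Its components lie in $S_k(N)_\oo$. By Proposition \ref{Prop:all}, we
can write
\[f=\sum_i\theta(h_i\varphi_i),\qquad
\varphi_i\in\cS^\circ(K)\otimes\oo[D^g],\quad h_i\in{\rm O}(V)(\A_f).\]
We apply $f\mapsto\rho_D(\gamma)^{-1}f|\gamma$ and average over a suitable
finite quotient of $G(\Z)$. The left hand side does not change. By
\eqref{Eq:theta}, each $\varphi_i$ is replaced by its average under
$(\varpi\otimes\rho_D)(G(\widehat\Z))$. By Proposition \ref{Prop:av}, this
average is an $\oo$-linear combination of translates $h\iota_K$. Thus $f$ lies
in the $\oo$-span of the theta series of the genus. These have integer
coefficients, and $\oo$ is faithfully flat over $\Z_{(p)}$. Hence $f$ lies in
their $\Z_{(p)}$-span. \qed

\section{From theta series to special cycles}\label{Sec:7}
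In this section, $n$ is large in terms of $r$ and $t$. We use the following
results of Nikulin \cite[Corollary 1.13.5, Theorem 1.14.2]{Ni}. An indefinite
even lattice whose rank exceeds the number of generators of its discriminant
group by at least $3$ splits off a hyperbolic plane, and it is unique in its
genus. Every isometry of its discriminant form lifts to the lattice. We also
note that the reflection in a vector of $L$ with $Q=-1$ acts trivially on $D$
and does not preserve $\DD$.

\subsection{Realization of cusp forms}
We fix an even unimodular lattice $L_1$ of signature $(n_1,2)$ with
$n_1\ge2r+2$. The Baily--Borel boundary has dimension at most one, so that a
neat cover of $X_{L_1}$ contains a complete subvariety of dimension $r$. As
$\lambda$ is ample, there is $z_1\in H_{2r}(X_{L_1},\Z)$ with
$\langle\lambda^r,z_1\rangle\ne0$.

For $1\le g\le r$, the form $F:=F^{(g)}_{z_1}$ has level one and nonzero
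constant term. Hence its restriction to each rational boundary component is
nonzero. Since ${\rm Sp}_{2j}(\Z[1/2])$ is dense in ${\rm Sp}_{2j}(\R)$ for all
$j$, the forms $F|\gamma$ with $\gamma\in G(\Z[1/2])$ have no common zero in
the Siegel half space or its rational boundary components. For each $s$, the
common zeros of those with $2^s\gamma$ integral form a Zariski closed subset of
the Satake compactification of level one. These subsets decrease with $s$.
Therefore finitely many forms $F|\gamma_i$ have no common zero.

We let $N_0\ge4$ be a power of $2$ which is a common level of these forms for
all $g\le r$. It depends only on $r$. With $N=2N_0|D|$, we define $\Delta$ as
the product of the following integers:
\begin{itemize}\setlength{\itemsep}{-3pt}
\item the $\Delta_0$ of Proposition \ref{Prop:all} for $1\le g\le r$;
\item $|\langle\lambda^r,z_1\rangle|$, and the primes excluded by Lemma
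\ref{Lem:mult} for the $F|\gamma_i$;
\item the order of ${\rm GL}_{n_1+2}(\Z/N\Z)$, which is a multiple of
$|G(\Z/N\Z)|$ for $g\le r$.
\end{itemize}
Then $\Delta\le(2|D|)^{c(r,t)}$, and $\Delta$ does not depend on $n$. Let
$p\nmid\Delta$ and $k:=1+n/2$. By Nikulin's results, we may assume that
$L=L_1\oplus K$ with $K=K_D\oplus E_8^j$.

\begin{Prop}\label{Prop:cusp}
Let $1\le g\le r$. Every cusp form $f$ of degree $g$, weight $k$ and type
$\rho_D$ with coefficients in $\oo$ is equal to $F_z^{(g)}$ for some
$z\in H_{2r}(X_L,\oo)$.
\end{Prop}
\begin{proof}
Let $\mathcal V$ be the $\oo$-module spanned by the functions $h\varphi$, where
$h\in{\rm O}(K\otimes\Q)(\A_f)$, and $\varphi\in\cS(V(\A_f)^g)$ is an
$\oo$-valued function with component $1_{L_q^g}$ at all $q\notin\Sigma$.

Each $\varphi\in\mathcal V$ is fixed by a principal congruence subgroup
$\Gamma'$ of $\Gamma_{L_1}$ whose level has its prime factors in $\Sigma$. By
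the choice of $\Delta$, its index is prime to $p$. Let
$z'\in H_{2r}(\Gamma',\Z_{(p)})$ be the transfer of $z_1$, divided by this
index. We push it forward to the stabilizer of $\varphi$, and put
$\mathcal K(\varphi):=F_{z'}(\varphi)$. This does not depend on $\Gamma'$. The
map $\mathcal K$ is linear, and it satisfies the analogue of \eqref{Eq:theta}
for $\gamma\in G(\Z[1/2])$. By \eqref{Eq:pull}, we have
\[\mathcal K\big(\varpi(\gamma_i)^{-1}1_{\widehat L_1^g}\otimes h\varphi_2\big)
=(F|\gamma_i)\,\theta(h\varphi_2)\qquad(\varphi_2\in\cS^\circ(K)).\]

Lemma \ref{Lem:mult} and Proposition \ref{Prop:all} give
$S_k(N)_\oo\subset\sum_i(F|\gamma_i)\Theta(K)$. Hence $f$ is a sum of terms
$\mathcal K(h\varphi)$ with $\varphi\in\cS^\circ(L)\otimes\oo[D^g]$. Averaging
as in Section \ref{Subsec:basis}, we find that $f$ is an $\oo$-linear
combination of forms
\[\mathcal K(hh'\iota_L),\qquad h'\in\prod_{q\in\Sigma}{\rm O}(V_q).\]

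We have $hh'\iota_L=\iota_{L'}$ for a lattice $L'\subset V$ in the genus of
$L$, whose discriminant form is identified with $D$. Thus
$\mathcal K(hh'\iota_L)$ is the generating series of a class in
$H_{2r}(X_{L'},\Z_{(p)})$. By Nikulin's results, there is an isometry
$L'\to L$ compatible with this identification. After composing with a
reflection, it preserves $\DD$. It then induces an isomorphism
$X_{L'}\cong X_L$ which respects all the classes $Z(T,\mu)$. This proves the
claim.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:main}}
We first compare the cycles in Theorem \ref{Thm:BLMM} with the $Z(T,\mu)$.
Statements of this kind can be found in \cite{BZ,LY,Lu}. We include the short
argument for large rank.

\begin{Lem}\label{Lem:span}
The $Z(T,\mu)$ with $T$ of size $r$ span $H^{2r}(X_L,\Q)$.
\end{Lem}
\begin{proof}
The class $Z(x)$ depends only on the span of $x$. So we may assume that
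$x\in(L^\vee)^j$ is a basis of a primitive sublattice of $L^\vee$, with
$j\le r$. Put $T:=Q(x)$ and $\mu:=x\bmod L^j$.

We claim that all such $x$ with given $(T,\mu)$ are $\Gamma_L$-equivalent. Glue
$L$ and $P:=K_D(-1)$ to an even unimodular lattice $M$. The projection
$M\to L^\vee$ is surjective with kernel $P$. The preimage $P_x$ of the lattice
spanned by $x$ is primitive in $M$, of rank at most $t+8+r$. If $x'$ has the
same invariants, then $x\mapsto x'$ and the identity of $P$ define an isometry
$P_x\to P_{x'}$. The orthogonal complement of $P_x$ is indefinite of large
rank. So this isometry extends to $M$, by \cite[Theorem 1.14.4]{Ni}. Its
restriction to $L$ acts trivially on $D$. A reflection in a vector of
$x^\perp\cap L$ with $Q=-1$ corrects the orientation, if necessary. This proves
the claim.

Therefore $Z(T,\mu)$ is the sum of $Z(x)(-\lambda)^{r-j}$ and of terms coming
from imprimitive tuples, whose saturations have smaller determinant. By
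induction on $\det T$, every $Z(x)\lambda^{r-j}$ lies in the span of the
$Z(T,\mu)$. Extending $T$ and $\mu$ by zeros does not change $Z(T,\mu)$. Now
Theorem \ref{Thm:BLMM} applies.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{Thm:main}]
(1) We show by induction on $g\le r$ that
\[H_{2r}(X_L,\oo)\longrightarrow M_k^{(g)}(\rho_D)^*_\oo,\qquad z\mapsto F_z^{(g)}\]
is surjective. For $g=0$, the target is $\oo$, and $z_1$ is mapped to the unit
$\langle(-\lambda)^r,z_1\rangle$.

For $g\ge1$, let $\Phi f$ be the form of degree $g-1$ with coefficients
$a_f({\rm diag}(T,0),(\mu,0))$. The operator $\Phi$ maps
$M_k^{(g)}(\rho_D)^*_\oo$ to $M_k^{(g-1)}(\rho_D)^*_\oo$, and
$\Phi F_z^{(g)}=F_z^{(g-1)}$. By the induction hypothesis, it suffices to treat
$f$ with $\Phi f=0$. By \eqref{Eq:star}, all the coefficients of such an $f$ at
matrices ${\rm diag}(T,0)$ vanish. Every singular index is
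${\rm GL}_g(\Z)$-equivalent to one of this shape. Hence $f$ is a cusp form, and
Proposition \ref{Prop:cusp} applies.

By faithful flatness, the map is also surjective over $\Z_{(p)}$. For $g=r$,
its kernel is the torsion submodule, by Lemma \ref{Lem:span}.

(2) Let $\alpha\in H^{2r}(X_L,\Z)$. By Lemma \ref{Lem:span}, we have
$\alpha=\sum x_iZ(T_i,\mu_i)$ in rational cohomology, with $x_i\in\Q$. The
linear form $l(f):=\sum x_ia_f(T_i,\mu_i)$ satisfies
$l(F_z^{(r)})=\langle\alpha,z\rangle$. By the surjectivity just proved, $l$
takes values in $\oo$ on $\mathcal M:=M_k^{(r)}(\rho_D)^*_\oo$.

The module $\mathcal M$ is free of finite rank, and an element with all
coefficients in $\mm$ lies in $\mm\mathcal M$. Hence the Fourier coefficients
generate the dual of $\mathcal M$. So $l$ is an $\oo$-linear combination of
Fourier coefficients. This means that, modulo torsion, $\alpha$ is an
$\oo$-linear combination of the $Z(T,\mu)$. By faithful flatness, we may take
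the coefficients in $\Z_{(p)}$.
\end{proof}

\section{Appendix A: The Koszul complex}\label{Sec:8}
The following is a version, allowing base points, of the classical
multiplication lemma of Castelnuovo and Mumford. It is important for us that
the statement does not involve $\dim J$.

\begin{Lem}\label{Lem:Koszul}
Let $Y$ be a projective variety of dimension $d$, let $\cF$ and $\cP$ be line
bundles, and let $Z\ge0$ be a Cartier divisor. Let $J\subset H^0(Y,\cP)$ be a
subspace whose base ideal contains $\cO(-Z)$. Suppose that
$H^i(Y,\cF\otimes\cP^{-i-1})=0$ for $1\le i\le d$. Then
\[H^0(Y,\cF(-(d+1)Z))\subset J\cdot H^0(Y,\cF\otimes\cP^{-1}).\]
\end{Lem}
\begin{proof}
Let $\mathcal Z_i$ and $\mathcal B_i$ be the sheaves of cycles and boundaries
in the Koszul complex with terms
$\mathcal K_i=\bigwedge^iJ\otimes\cF\otimes\cP^{-i}$. The base ideal
annihilates the homology, so that $\mathcal Z_i(-Z)\subset\mathcal B_i$. We
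have exact sequences
\[0\longrightarrow\mathcal Z_{i+1}\longrightarrow\mathcal K_{i+1}
\longrightarrow\mathcal B_i\longrightarrow0 .\]

We claim that, for $0\le i\le d$, the image of
$H^i(\mathcal Z_i(-(d+1-i)Z))$ in $H^i(\mathcal B_i)$ comes from
$H^i(\mathcal K_{i+1})$. For $i\ge1$, the last group is zero. So the claim for
$i$ implies that the map
\begin{equation}\label{Eq:zero}
H^i(\mathcal Z_i(-(d+1-i)Z))\longrightarrow H^i(\mathcal Z_i)
\end{equation}
is zero. This map is also zero for $i=d+1$.

We argue by descending induction. A class in $H^i(\mathcal Z_i(-(d+1-i)Z))$
maps to $H^i(\mathcal B_i(-(d-i)Z))$. Its coboundary lies in
$H^{i+1}(\mathcal Z_{i+1}(-(d-i)Z))$, and it dies in
$H^{i+1}(\mathcal Z_{i+1})$ by the vanishing of \eqref{Eq:zero} for $i+1$. This
gives the claim for $i$. Since $\mathcal Z_0=\cF$, the case $i=0$ is the lemma.
\end{proof}

\section{Appendix B: Averages of Schwartz functions}\label{Sec:9}
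The use of the free orbit in the mixed model is familiar from the theta
correspondence in the stable range. Here we have to keep track of denominators.

\begin{Prop}\label{Prop:av}
Let $K$ be an admissible lattice of any signature, with discriminant form $D$.
Suppose that $p\nmid q\,|G(\F_q)|$ for all $q\in\Sigma$. Then the average under
$(\varpi\otimes\rho_D)(G(\widehat\Z))$ of any element of
$\cS^\circ(K)\otimes\oo[D^g]$ is an $\oo$-linear combination of the $h\iota_K$
with $h\in\prod_{q\in\Sigma}{\rm O}(V_q)$.
\end{Prop}
\begin{proof}
The statement is local, so we fix $q\in\Sigma$. We use the mixed model given by
$K_q=\Z_q^{2g}\oplus K_0\oplus\Z_q^{2g}$. In it, the $q$-component of $\iota_K$
is $1_{M_{2g}(\Z_q)}\otimes\iota_0$, where $\iota_0$ is the corresponding
element for $K_0$. Let $\mathcal N$ be the $\oo[{\rm O}(V_q)]$-module which it
generates.

For $w=(w_1,w_2)\in V_0^g\times V_0^g$, let $W(w)$ be the Heisenberg operator
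\[(W(w)\phi)(v):=\chi\big(\tr(w_2,v)+\tfrac12\tr(w_1,w_2)\big)\,\phi(v+w_1)\]
on $\cS(V_0^g)$, where $\chi$ is the additive character defining $\varpi$. It
satisfies $\varpi_0(x)^{-1}W(w)\varpi_0(x)=W(wx)$. Let $J_g$ be the standard
alternating matrix. The stabilizer of $U'$ in ${\rm O}(V_q)$ contains elements
acting on $\widehat\varphi$ in the following ways \cite{Ku}:
\begin{itemize}\setlength{\itemsep}{-3pt}
\item[(a)] $\widehat\varphi(b)\mapsto|\det u|^{-g}\widehat\varphi(u^{-1}b)$,
for $u\in{\rm GL}_{2g}(\Q_q)$;
\item[(b)] multiplication by any additive character of the alternating matrix
$bJ_g{}^tb$;
\item[(c)] $\widehat\varphi(b)\mapsto W(wb)\widehat\varphi(b)$, for
$w\in V_0^{2g}$.
\end{itemize}

Put $C_s:=1+q^sM_{2g}(\Z_q)$. All the decompositions of $V_q$ in the definition
of $\cS^\circ(V_q)$ are conjugate, by Witt's theorem. In view of this and (a),
it suffices to show that $\mathcal N$ contains the average of
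$1_{C_s}\otimes\phi\otimes e_\mu$ for all large $s$, where $\phi$ is a given
$\oo$-valued function in $\cS(V_0^g)$.

By (a), and by inclusion and exclusion over the lattices between $q\Z_q^{2g}$
and $\Z_q^{2g}$, the module $\mathcal N$ contains
$1_{{\rm GL}_{2g}(\Z_q)}\otimes\iota_0$. The condition
$bJ_g{}^tb\equiv J_g\bmod q^s$ defines the subset $\Omega_s:=C_sG(\Z_q)$ of
${\rm GL}_{2g}(\Z_q)$. By (b), and since $q$ is a unit in $\oo$, we get
$1_{\Omega_s}\otimes\iota_0\in\mathcal N$.

Next, we can write
\[\phi\otimes e_\mu=\sum_ic_iW(w_i)\iota_0\qquad(c_i\in\oo).\]
Indeed, a combination of multiplications by characters cuts $\iota_0$ down to
the characteristic function of any small ball in $\mu+K_0^g$, tensored with
$e_\mu$. Translations then move this ball to any position.

By (c), $\mathcal N$ contains the function
$\Psi(b):=1_{\Omega_s}(b)\sum_ic_iW(w_ib)\iota_0$. Let $s$ be so large that
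$W(w_iu)\iota_0=W(w_i)\iota_0$ for all $u\in C_s$, and that $C_s\cap G(\Z_q)$
fixes $\phi\otimes e_\mu$. As $\iota_0$ is invariant under
$\varpi_0\otimes\rho_D$, we have
\[\Psi(ux)=(\varpi_0\otimes\rho_D)(x)^{-1}(\phi\otimes e_\mu)\qquad
(u\in C_s,\ x\in G(\Z_q)).\]
By \eqref{Eq:mixed}, the average of $1_{C_s}\otimes\phi\otimes e_\mu$ is
therefore $|G(\Z/q^s\Z)|^{-1}\Psi$. The order of this group is prime to $p$, so
the average lies in $\mathcal N$.
\end{proof}

\end{document}
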